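# Iterative Hessian sketch with Gaussian sketch size at fast-transform cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pilanci and Wainwright proved that the iterative Hessian sketch for convex-constrained least squares converges at rate $\rho$ with a dense sketch of $m=O(\mathcal W^2/\rho^2)$ rows, where $\mathcal W$ is the Gaussian width of the tangent cone. Known fast sketches need extra logarithmic factors in $m$, a special cone, or $m$ polynomially smaller than the number $n$ of observations. We remove all three restrictions. We construct an oblivious sketch that is applied in $O(n\log m)$ operations per vector and needs only $O(\mathcal W^2/\rho^2)$ rows, for every convex constraint set and throughout the range $m\le n$. The main ingredient is a random $N\times N$ orthogonal matrix, applicable in $O(N\log N)$ operations, whose bilinear forms have the subgaussian tails of a Haar matrix. It also gives Johnson–Lindenstrauss and restricted isometry matrices with the Gaussian number of rows and $O(n\log m)$ multiplication time, for all parameters.

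## 1. Previous and new results

Let $A\in\mathbb R^{n\times d}$ and $y\in\mathbb R^n$. Let $\mathcal C\subseteq\mathbb R^d$ be nonempty and convex, with $A\mathcal C$ closed (for example, $\mathcal C$ compact or polyhedral). Let $x^{\rm LS}$ minimize $\|Ax-y\|$ over $\mathcal C$, and write $\|x\|_A=\|Ax\|/\sqrt n$. With $\mathbb B$ the Euclidean unit ball and $g$ a standard Gaussian vector, put
$$
w(T)=\mathbb E\sup_{v\in T}|\langle g,v\rangle|,\qquad
\mathcal K=\{sA(x-x^{\rm LS}):s\ge0,\ x\in\mathcal C\},\qquad
\mathcal W=w(\mathcal K\cap\mathbb B).
$$
The iterative Hessian sketch (IHS), with the normalization absorbed into the $m\times n$ matrices $S_t$, is
$$
x^{t+1}\in\arg\min_{x\in\mathcal C}\Big\{\tfrac12\|S_tA(x-x^t)\|^2-\langle A^\top(y-Ax^t),x\rangle\Big\}.\tag{1}
$$

### 1.1 The best previous results

Pilanci and Wainwright [PW, Theorem 2, Lemma 1, Corollary 1] prove that the error of (1) decays like $\rho^t$ in two settings:

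- Dense subgaussian sketches need $m\gtrsim\mathcal W^2/\rho^2$ and cost $O(mn)$ per column of $A$.
- Randomized orthonormal system (ROS) sketches cost $O(n\log m)$ per column. They need $m\gtrsim\mathcal W^2\log^4(d)/\rho^2$, and the cone must be "self-bounding".

Later work narrowed this gap in three directions.

**General sets.** Oymak, Recht and Soltanolkotabi [ORS] showed that ROS sketches embed arbitrary sets, at the price of a factor $\log^4n$ in $m$. For sparse vectors the logarithmic loss has been reduced [NPW, HR, BIK]. For ROS sketches it cannot be removed, even for subspaces [Tr].

**Small sketches.** Starting with [AC], fast transforms with the Gaussian number of rows were constructed for finite sets and sparse vectors [AL1, AR, BK, JPSSS, Ch]. At fixed distortion, their $O(n\log n)$ running time requires $m$ to be at most about $\sqrt n$. Batching columns through fast matrix multiplication [BK] widens this range, to an extent that depends on the matrix multiplication exponents.

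**Subspaces.** Fast sketches with $O(d/\rho^2)$ rows embed the whole range of $A$ [CDDR, Ya]. Subspace embeddings also underlie IHS with sparse sketches [CD], with one reused sketch [WX], and with optimal momentum in the unconstrained case [LP]. These results pay for $d$ instead of $\mathcal W^2$. For a well-conditioned Lasso with an $s$-sparse solution, $\mathcal W^2$ is only $O(s\log(ed/s))$.

| Sketch | Rows $m$, up to constants | Cost per column | Cones |
|---|---|---|---|
| Subgaussian [PW] | $\mathcal W^2/\rho^2$ | $mn$ | all |
| ROS [PW] | $\mathcal W^2\log^4(d)/\rho^2$ | $n\log m$ | self-bounding |
| ROS [ORS] | $\mathcal W^2\log^4(n)/\rho^2$ | $n\log m$ | all |
| ROS followed by a Gaussian | $\mathcal W^2/\rho^2$ | $n\log n+m^2\log^4n$ | all |
| Two Hadamard rounds [Ya] | $d/\rho^2$ | $n\log n$ | all |
| **Theorem 1** | $\mathcal W^2/\rho^2$ | $n\log m$ | all |

### 1.2 What is new

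Costs count real arithmetic operations and draws of Gaussians or uniform integers. Matrices are stored in factored form.

For each $n$ and each power of two $m\in[2,n]$, we construct a distribution $\mathcal D_{m,n}$ on $m\times n$ matrices $S$. It depends only on $m$ and $n$, and it has two computational properties:

- $Sv$ can be computed in $O(n\log m)$ operations.
- $\mathcal D_{m,n}$ can be sampled in $O(n\log m)$ operations, up to total variation error $\exp(-m^{1/200})$.

Rounding $m$ to a power of two affects only constants. If a statement below calls for $m>n$, use $S=I_n$.

**Theorem 1 (IHS).** *There is an absolute constant $C_0$ with the following property. Fix any $A,y,\mathcal C$ as above, any $x^0\in\mathbb R^d$ and any $\rho\in(0,1/2]$. Let*
$$m\ge C_0(\mathcal W+1)^2/\rho^2,$$
*draw one $S\sim\mathcal D_{m,n}$, and use $S_t=S$ for all $t$. With probability at least $1-\exp(-\rho^2m/C_0)$, the iterates (1) exist and*
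$$\|x^t-x^{\rm LS}\|_A\le\rho^t\|x^0-x^{\rm LS}\|_A\qquad\text{for all }t\ge0.$$
*On the same event, this also holds for every starting point in $\mathcal C$.*

Thus $SA$ is formed once, in $O(nd\log m)$ operations. Each iteration then takes one gradient evaluation and one $m\times d$ subproblem. The order $\min\{n,\mathcal W^2/\rho^2\}$ is worst-case optimal for this guarantee among all oblivious sketches, fast or not (Section 6).

Theorem 1 follows from a version of Gordon's embedding theorem for fast matrices, with no logarithmic loss.

**Theorem 2 (embedding arbitrary sets).** *There is an absolute constant $C_1\ge1$ such that, for every $T\subseteq\mathbb B$, $u\ge1$ and $m\ge(w(T)+u)^2$, a matrix $S\sim\mathcal D_{m,n}$ satisfies*
$$\sup_{v,v'\in T}|\langle Sv,Sv'\rangle-\langle v,v'\rangle|\le C_1\frac{w(T)+u}{\sqrt m}$$
*with probability at least $1-e^{-u^2}$.*

The standard width bounds give two special cases, each with multiplication time $O(n\log m)$ and no restriction on the parameters:

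- $m=O(\varepsilon^{-2}\log(2|X|/\xi))$ rows preserve the norms of a finite set $X$ within $1\pm\varepsilon$, with probability $1-\xi$.
- $m=O(\varepsilon^{-2}s\log(en/s))$ rows give the restricted isometry property of order $s$ and level $\varepsilon$.

To our knowledge, both were open beyond the square-root range described above.

Call a random orthogonal $N\times N$ matrix $R$ **$K$-subgaussian** if
$$\mathbb E\,e^{\langle y,Rx\rangle}\le\exp\Big(\frac{K^2\|x\|^2\|y\|^2}{2N}\Big)\qquad\text{for all }x,y\in\mathbb R^N.$$
A **scheme** in dimension $N$ first draws a *seed*, and then draws an orthogonal matrix $R$ from a law determined by the seed. It has **parameters $(K,\xi,\kappa)$** if:

1. With probability at least $1-\xi$ the seed is *good*, meaning that the conditional law of $R$ is $K$-subgaussian.
2. Drawing the seed, drawing $R$, and applying $R$ or $R^\top$ to a vector each take at most $\kappa N$ operations.

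**Theorem 3 (fast subgaussian rotations).** *There are absolute constants $K,C$ such that every power of two $N\ge2$ admits a scheme with parameters $(K,\exp(-N^{1/200}),C\log N)$.*

Our absolute constants are extremely large. The results concern the order of growth, and we make no claim about practical speed.

### 1.3 Method and credits

The restricted isometry theorem for Hadamard matrices gives a fast orthogonal matrix whose $k\times k$ submatrices all have small norm, for $k\le N/\operatorname{polylog}N$. The main step extends this to $k$ proportional to $N$. We connect small random rotations by random permutations. Expansion of the permutations confines the obstruction to $N/\operatorname{polylog}N$ coordinates, and the Hadamard construction controls the mass on any set of that size. A bounded number of products then yields subgaussian tails.

Several ingredients come from earlier work. Splitting a vector into large and small coordinates before applying random signs is from [AL2, KW]. Improving flatness by iteration is from [AL1, AR]. Combining small dense blocks with an expander follows the Euclidean sections of [GLR, GLW]. The decoupling and chaining in Section 5 are standard (compare [Di, ORS]). The variational inequality in Section 6 is from [PW].

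## 2. Notation and tools

The letters $C,c$ denote positive absolute constants that may change from line to line. Logarithms are natural. A *sign matrix* is a diagonal matrix with independent uniform $\pm1$ entries. The normalized $N\times N$ Walsh–Hadamard matrix $H$ is symmetric and orthogonal, and is applied in $O(N\log N)$ operations.

We use the following known facts.

**(F1) Restricted isometry** ([RV]; this form follows from [Di, Theorem 4.1]). Let $\Omega\subseteq[N]$ contain each index independently with probability $1/2$. Let $s\ge2$ and $\delta,\xi\in(0,1)$ satisfy $N\ge Cs\delta^{-2}\max\{\log^4N,\log(1/\xi)\}$. With probability at least $1-\xi$, every $s$-sparse $x$ satisfies $\big|2\|(Hx)_\Omega\|^2-\|x\|^2\big|\le\delta\|x\|^2$.

**(F2) Convex concentration** [BLM, Theorem 6.10]. A convex $\ell$-Lipschitz function $f$ of independent signs satisfies $\mathbb P(f>\mathbb Ef+t)\le e^{-t^2/(8\ell^2)}$.

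**(F3) Chernoff bound** [Ho]. If $X$ is binomial or hypergeometric and $t\ge6\,\mathbb EX$, then $\mathbb P(X\ge t)\le2^{-t}$.

**(F4) Majorizing measures** [Ta]. Every finite subset $T$ of a Euclidean space has subsets $T_j$, $j\ge0$, with $|T_j|\le2^{2^j}$ and $\sup_{v\in T}\sum_j2^{j/2}\operatorname{dist}(v,T_j)\le Cw(T)$.

**(F5) Subgaussian variables** [BLM, Section 2.3]. Say that $X$ has *variance proxy* $\sigma^2$ if $\mathbb Ee^{\lambda X}\le e^{\lambda^2\sigma^2/2}$ for all real $\lambda$. Then $\mathbb P(|X|>\sigma\sqrt{2p})\le2e^{-p}$. Proxies add over independent sums, and a sign has proxy $1$. Conversely, a symmetric $X$ with $\mathbb P(|X|>\sigma\sqrt p)\le e^{-p}$ for all $p\ge1$ has proxy $C\sigma^2$.

For real $k\ge1$, a vector $z\in\mathbb R^N$ and an $N\times N$ matrix $X$, define
$$\|z\|_{[k]}=\max_{|I|\le k}\|z_I\|,\qquad \nu_k(X)=\max_{|I|,|J|\le k}\|X_{I,J}\|_{\rm op}.$$
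For $k\le N$, let $\mathcal N_k$ be the union of minimal $1/4$-nets of the unit spheres of all $\lfloor k\rfloor$-dimensional coordinate subspaces. The usual volume and approximation arguments give
$$\log|\mathcal N_k|\le k\log(25N/k)\le4\sqrt{kN},\tag{2}$$
$$\|z\|_{[k]}\le2\max_{x\in\mathcal N_k}|\langle x,z\rangle|,\qquad \nu_k(X)\le2\max_{x,y\in\mathcal N_k}|\langle y,Xx\rangle|.\tag{3}$$
To *split a unit vector $z$ at level $k$* is to write $z=z^h+z^l$, where $z^h$ keeps the entries of magnitude greater than $k^{-1/2}$. Then $z^h$ has at most $k$ nonzero entries and $\|z^l\|_\infty\le k^{-1/2}$.

## 3. Two lemmas on random signs

**Lemma 4.** *Let $X$ be a fixed orthogonal matrix and let $D,D'$ be independent sign matrices. For unit vectors $x,y$ and $\alpha\in[1/N,1]$,*
$$\mathbb P\big(|\langle y,D'XDx\rangle|>\nu_{\sqrt\alpha N}(X)+5\alpha^{1/4}\big)\le e^{-\alpha N}.$$

*Proof.* Split $x$ and $y$ at level $k=\sqrt\alpha N$. Then
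$$\langle D'y,XDx\rangle=\langle D'y^h,XDx^h\rangle+\langle D'y,XDx^l\rangle+\langle D'y^l,XDx^h\rangle.$$
The first term has magnitude at most $\nu_k(X)$. The second term given $D'$, and the third given $D$, are sums of signs with variance proxy $1/k$. By (F5) with $p=3\alpha N$, both have magnitude at most $\sqrt6\,\alpha^{1/4}$, except with probability $4e^{-3\alpha N}\le e^{-\alpha N}$. ∎

For $K\ge1$ and $0<\theta\le1/2$, say that a random orthogonal matrix $R$ has **type $(K,\theta)$** if
$$\mathbb P\big(|\langle y,Rx\rangle|>K(p/N)^\theta\big)\le e^{-p}$$
for all unit $x,y$ and all $p\ge1$. The condition is automatic for $p\ge N$.

**Lemma 5 (amplification).** *Let $R_1,R_2$ have type $(K,\theta)$ and let $D$ be a sign matrix, all three independent. Let $0<a<\theta$ with $a\ne1/4$. Then $R_1^\top DR_2$ has type $(K',\min\{2a,1/2\})$, where $K'$ depends only on $K,\theta,a$.*

*Proof.* The constants $K_1,K_2$ below depend only on $K,\theta,a$. Fix unit $x,y$ and $p\in[1,N]$. Put $k=\lceil p\rceil$, $u=R_1y$ and $v=R_2x$.

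For each integer $\ell\in[k,N]$, apply the type bound with exponent $\ell\log(25N/\ell)+3\ell$ in place of $p$, and take a union bound over $\mathcal N_\ell$. By (2) and (3), except with probability $2e^{-3\ell}$,
$$\max\{\|u\|_{[\ell]},\|v\|_{[\ell]}\}\le2K\Big(\frac\ell N\Big(3+\log\frac{25N}\ell\Big)\Big)^\theta\le K_1(\ell/N)^a.$$
These bounds hold for all such $\ell$ except with probability $3e^{-3p}$. Condition on $u,v$ satisfying them. The $\ell$-th largest entry of either vector then has magnitude at most $K_1(\ell/N)^a/\sqrt\ell$.

Let $E$ consist of the indices of the $k$ largest entries of $u$ and of the $k$ largest entries of $v$, in magnitude. Since $|E|\le2k$,
$$\sum_{i\in E}|u_iv_i|\le2K_1^2(k/N)^{2a}.$$
The remaining sum $\sum_{i\notin E}D_{ii}u_iv_i$ has variance proxy
$$\sigma^2=\sum_{i\notin E}u_i^2v_i^2\le\frac12\sum_{i\notin E}(u_i^4+v_i^4)\le\frac{K_1^4}{N^{4a}}\sum_{k<\ell\le N}\ell^{4a-2}\le
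\begin{cases}K_2\,(k/N)^{4a}/k,&a<1/4,\\ K_2/N,&a>1/4.\end{cases}$$
Its magnitude is at most $\sigma\sqrt{6p}$, except with probability $2e^{-3p}$. The claim follows because $p\le k\le2p$ and $5e^{-3p}\le e^{-p}$. ∎

**Corollary 6.** *If $R$ has type $(K,1/32)$, then a suitable product of $32$ independent copies of $R$ or $R^\top$ and $31$ independent sign matrices is $K'$-subgaussian, where $K'$ depends only on $K$.*

*Proof.* Apply Lemma 5 five times, each time with $a=0.9\,\theta$. The first four applications raise the exponent to $1.8^4/32=0.32805$. In the fifth, $a>1/4$, so the exponent becomes $1/2$. The bilinear forms of the product are symmetric random variables, because of the middle sign matrix. Now apply (F5). ∎

## 4. Fast subgaussian rotations

**Proposition 7.** *There is an absolute constant $N_0$ such that the following holds. Let $N\ge N_0$ be a power of two, let $\log^5N\le\Lambda\le N^{1/100}$, and let $B$ be the least power of two with $B\ge\Lambda^{28}$. Suppose that dimension $B$ admits a scheme with parameters $(K,1/B,\kappa)$, where $K\ge1$. Then dimension $N$ admits a scheme with parameters*
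$$\big(K',\ e^{-\sqrt\Lambda},\ C(\log N+\kappa)\big),$$
*where $K'\ge1$ depends only on $K$.*

*Proof.* Put
$$\tau=\Lambda^{-2},\qquad\eta=\tau^{13},\qquad M=N/B.$$
Then
$$B\ge\tau^{-14},\qquad N\ge\tau^{-50},\qquad M\ge\tfrac12\tau^{-36}.\tag{4}$$
By taking $N_0$ large, we may assume that $\tau$ is smaller than any given absolute constant. Partition $[N]$ into $M$ consecutive *blocks* of size $B$.

**The construction.** The seed consists of the following independent objects:

- sign matrices $D_0,D,D'$;
- uniform permutations $\pi_1,\pi_2$ of $[N]$, with matrices $\Pi_1,\Pi_2$ that move coordinate $j$ to $\pi_1(j)$ and $\pi_2(j)$, respectively;
- block diagonal matrices $V_1,V_2,V_3$, whose $3M$ diagonal blocks are generated independently by the given scheme, each from its own seed.

Define the orthogonal matrices
$$U=HD_0H,\qquad F=HD'UD,\qquad\Gamma=V_3\,\Pi_2^\top V_2\,\Pi_1V_1F^\top.$$
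Given the seed, draw fresh sign matrices $D_1,D_2,D_3$ and set
$$R_0=D_3\,\Gamma\,D_2\,U\,D_1.$$
We will show that $R_0$ has type $(CK,1/32)$ for most seeds. The scheme outputs the product of copies of $R_0$ given by Corollary 6.

**Step 1: small submatrices of $U$.** Except with probability $Ne^{-c\Lambda}$,
$$\nu_k(U)\le\sqrt{\Lambda k/N}\qquad\text{for all }k\in[1,N].\tag{5}$$
It suffices to check integers $k<N/\Lambda$. Let $\Omega=\{i:(D_0)_{ii}=1\}$, so that $x^\top Ux=2\|(Hx)_\Omega\|^2-\|x\|^2$. Since $\Lambda\ge\log^5N$, (F1) applies with $s=2k$, $\delta=\sqrt{\Lambda k/N}$ and $\xi=e^{-c\Lambda}$. It bounds by $\delta$ the norm of each principal submatrix of the symmetric matrix $U$ of size at most $2k$. Every $k\times k$ submatrix lies inside one of these. A union bound over $k$ proves (5).

From now on, fix $U$ satisfying (5). If $\alpha\le\tau^2$, then $\Lambda\le\alpha^{-1/4}$, so $\nu_{\sqrt\alpha N}(U)\le\alpha^{1/8}$. By Lemma 4, for all unit $x,y$,
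$$\mathbb P\big(|\langle y,D'UDx\rangle|>6\alpha^{1/8}\big)\le e^{-\alpha N}\qquad(1/N\le\alpha\le\tau^2).\tag{6}$$

**Step 2: $F$ spreads any fixed vector.** We claim that for every unit $z$ and every $\alpha\in[\tau,1]$,
$$\mathbb P\big(\|Fz\|_{[\alpha N]}>15\alpha^{1/4}\big)\le e^{-\tau^6N}.\tag{7}$$
Let $u=UDz$ and $k=\tau^5N$. By (2), $\log|\mathcal N_k|\le4\tau^{5/2}N\le\tau^2N/2$. Apply (6) at the value $\tau^2$ to each $y\in\mathcal N_k$. By (3), except with probability $e^{-\tau^2N/2}$,
$$\|u\|_{[k]}=\|D'u\|_{[k]}\le12\tau^{1/4}.$$
Split $u$ at level $k$. Then
$$\|Fz\|_{[\alpha N]}\le\|u\|_{[k]}+f,\qquad f=\|HD'u^l\|_{[\alpha N]}.$$
Given $D$, the quantity $f$ is a convex $k^{-1/2}$-Lipschitz function of the signs in $D'$. Each coordinate of $HD'u^l$ has fourth moment at most $3/N^2$. Hölder's inequality therefore gives
$$\mathbb E_{D'}f\le(\alpha N)^{1/4}\big(\mathbb E_{D'}\|HD'u^l\|_4^4\big)^{1/4}\le(3\alpha)^{1/4}.$$
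By (F2), $f\le(3\alpha)^{1/4}+\tau^{1/4}$ except with probability $e^{-\tau^{11/2}N/8}$. The two failure probabilities sum to at most $e^{-\tau^6N}$, which proves (7).

**Step 3: four likely events.** Fix $\alpha\in[\tau,1]$ and put $\beta=\alpha^{1/4}\ge\tau$. Call a subset of $[N]$ *small* if it is a union of at most $2\beta M$ blocks. Call a diagonal block of $V_i$ *exceptional* if its own seed is not good.

**(a)** *Each $V_i$ has at most $\eta M/3$ exceptional blocks.*

A block is exceptional with probability at most $1/B\le\tau\eta\le\eta/18$. By (F3), (a) fails with probability at most $3\cdot2^{-\eta M/3}$.

For the rest of Step 3 and for Step 4, condition on block seeds satisfying (a). The diagonal blocks remain independent, and the non-exceptional ones are $K$-subgaussian.

**(b)** *For $i=1,2$ and every small set $I$, at most $\eta M/3$ blocks contain more than $12\beta B$ points of $\pi_i(I)$.*

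If this fails for $\pi_i$, there are a small set $I$ and a union $G$ of more than $\eta M/3$ blocks with $|\pi_i(I)\cap G|>12\beta|G|$. For fixed $I$ and $G$, the size of this intersection is hypergeometric with mean at most $2\beta|G|$. By (F3), the event has probability at most
$$2^{-12\beta|G|}\le2^{-4\beta\eta BM}\le2^{-4M},$$
because $\beta\eta B\ge1$ by (4). There are at most $4^M$ pairs $(I,G)$. So (b) fails with probability at most $2\cdot4^{-M}$.

**(c)** *Every non-exceptional block $Q$ of $V_2$ satisfies $\nu_{12\beta B}(Q)\le CK\alpha^{1/16}$.*

Put $\gamma=12\beta$. The claim is trivial if $\gamma\ge1$. Otherwise use the net $\mathcal N_{\gamma B}$ in $\mathbb R^B$, which has at most $e^{8\sqrt\gamma B}$ pairs. For each pair, $\langle y,Qx\rangle$ has variance proxy $K^2/B$. By (F5) with $p=9\sqrt\gamma B$, and by (3),
$$\nu_{\gamma B}(Q)\le2\sqrt{18}\,K\gamma^{1/4}$$
except with probability $2e^{-\sqrt\gamma B}$. So (c) fails with probability at most $2Me^{-\tau B}$.

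**(d)** *Every unit vector $x$ with at most $\alpha N$ nonzero entries satisfies $\|V_1F^\top x\|_{[\eta N]}\le30\alpha^{1/4}$.*

Condition on $V_1$, which is independent of $F$. By (2), $\log|\mathcal N_{\eta N}|\le4\tau^{13/2}N\le\tau^6N/2$. Hence (7) gives $\|FV_1^\top z\|_{[\alpha N]}\le15\alpha^{1/4}$ for all $z\in\mathcal N_{\eta N}$, except with probability $e^{-\tau^6N/2}$. On that event, (3) gives
$$\|V_1F^\top x\|_{[\eta N]}\le2\max_{z\in\mathcal N_{\eta N}}|\langle FV_1^\top z,x\rangle|\le30\alpha^{1/4}.$$

**Step 4: large submatrices of $\Gamma$.** Keep $\alpha$ fixed. Let $x,y\in\mathcal N_{\alpha N}$ and put $z=F^\top x$.

Let $I$ be the union of the exceptional blocks of $V_1$ and the blocks on which $z$ has squared norm greater than $1/(\beta M)$. Define $J$ in the same way from $V_3$ and $y$. Each consists of at most $\eta M/3+\beta M$ blocks, so both are small. They are determined by $x,y,F$ and the block seeds.

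Write $z_I$ for $z$ with its entries outside $I$ set to zero, and put $P=\Pi_2^\top V_2\Pi_1$. Then
$$\langle y,\Gamma x\rangle=
\underbrace{\langle P^\top V_3^\top y,\;V_1z_{I^c}\rangle}_{Y_1}
+\underbrace{\langle y_{J^c},\;V_3PV_1z_I\rangle}_{Y_2}
+\underbrace{\langle\Pi_2V_3^\top y_J,\;V_2\Pi_1V_1z_I\rangle}_{Y_3}.$$

*The terms $Y_1$ and $Y_2$.* Condition on everything except $V_1$. Then $q=P^\top V_3^\top y$ is a fixed unit vector, and $Y_1$ is a sum of independent contributions from non-exceptional blocks. Writing $q_{(j)}$ for the restriction of $q$ to block $j$, its variance proxy is at most
$$\sum_{j=1}^M\frac{K^2}{B}\,\|q_{(j)}\|^2\,\frac1{\beta M}=\frac{K^2}{\beta N}.$$
The same bound holds for $Y_2$ after conditioning on everything except $V_3$. Apply (F5) with $p=9\sqrt\alpha N$, and take a union bound over the at most $e^{8\sqrt\alpha N}$ pairs $(x,y)$. Except with probability $4e^{-\sqrt\alpha N}$, all pairs satisfy
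$$|Y_1|,\ |Y_2|\le K\sqrt{18\sqrt\alpha/\beta}=\sqrt{18}\,K\alpha^{1/8}.\tag{8}$$

*The term $Y_3$.* We bound it deterministically on the events (b), (c) and (d). Put $a=\Pi_1V_1z_I$ and $b=\Pi_2V_3^\top y_J$. These vectors have norm at most $1$. They are supported on $\pi_1(I)$ and $\pi_2(J)$, since $V_1$ and $V_3$ are block diagonal. If $Q_j$ is the $j$-th diagonal block of $V_2$, then
$$Y_3=\sum_{j=1}^M\langle b_{(j)},Q_ja_{(j)}\rangle.$$
Call block $j$ *bad* if $Q_j$ is exceptional, or if the block contains more than $12\beta B$ points of $\pi_1(I)$, or more than $12\beta B$ points of $\pi_2(J)$. By (a) and (b), the bad blocks cover at most $\eta N$ coordinates.

By (c) and Cauchy–Schwarz, the other blocks contribute at most
$$CK\alpha^{1/16}\sum_j\|a_{(j)}\|\,\|b_{(j)}\|\le CK\alpha^{1/16}$$
in absolute value. The bad blocks contribute at most $\|a\|_{[\eta N]}$. Since $V_1z_I=(V_1z)_I$, event (d) gives
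$$\|a\|_{[\eta N]}\le\|V_1F^\top x\|_{[\eta N]}\le30\alpha^{1/4}.$$

Combining these bounds with (8) and (3) yields $\nu_{\alpha N}(\Gamma)\le CK\alpha^{1/16}$. By (4) and $M\le N\le e^\Lambda$, the total failure probability in Steps 3 and 4 is at most
$$3\cdot2^{-\eta M/3}+2\cdot4^{-M}+2Me^{-\tau B}+e^{-\tau^6N/2}+4e^{-\sqrt\tau N}\le e^{-\Lambda}.$$
Apply this to $\alpha=1$ and to all values $\alpha=2^j\tau<1$ with $j\ge0$. Since $\nu_k$ is nondecreasing in $k$, we obtain, except with probability $Ne^{-\Lambda}$,
$$\nu_{\alpha N}(\Gamma)\le CK\alpha^{1/16}\qquad\text{for all }\alpha\in[\tau,1].\tag{9}$$

**Step 5: conclusion.** The seed satisfies (5) and (9) except with probability $Ne^{-c\Lambda}+Ne^{-\Lambda}\le e^{-\sqrt\Lambda}$. Fix such a seed, unit vectors $x,y$, and $p=\alpha N\in[1,N]$. Each of the following bounds holds except with probability $e^{-p}$.

- If $\alpha\le\tau^2$, condition on $D_3$ and apply (6) to $D_2UD_1$. This gives $|\langle y,R_0x\rangle|\le6\alpha^{1/8}$.
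- If $\alpha>\tau^2$, condition on $D_1$ and apply Lemma 4 to $D_3\Gamma D_2$. Since $\sqrt\alpha\ge\tau$, (9) gives $|\langle y,R_0x\rangle|\le CK\alpha^{1/32}+5\alpha^{1/4}$.

So $R_0$ has type $(CK,1/32)$. Corollary 6, applied to conditionally independent copies with this same seed, produces a $K'$-subgaussian matrix.

That matrix is a product of a bounded number of Hadamard, sign and permutation matrices and of the matrices $V_i,V_i^\top$. Drawing the seed, drawing the matrix, and applying it or its transpose therefore each cost $O(N\log N+M\kappa B)=O(N(\log N+\kappa))$. ∎

**Proof of Theorem 3.** A Haar orthogonal matrix in dimension $B$ is $1$-subgaussian. Indeed, the $2k$-th moment of a coordinate of a uniform unit vector is
$$\frac{(2k-1)!!}{B(B+2)\cdots(B+2k-2)}\le\frac{(2k-1)!!}{B^k},$$
and its odd moments vanish. Gram–Schmidt applied to a Gaussian matrix thus gives a scheme with parameters $(1,0,O(B^2))$.

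Enlarge $N_0$ so that $\log^5N\le N^{1/100}$ for all $N\ge N_0$. We define three families of schemes. Each uses the Haar scheme in dimensions below $N_0$. For $N\ge N_0$, each is obtained from Proposition 7 as follows.

1. Take $\Lambda=\log^5N$ and Haar blocks. Then $B\le2\log^{140}N$, so $\kappa=O(\log^{280}N)$. The seed fails with probability at most $e^{-\log^{5/2}N}\le1/N$.
2. Take $\Lambda=\log^5N$ and blocks from family 1. Then $\kappa=O(\log N+(\log\log N)^{280})=O(\log N)$. The seed again fails with probability at most $1/N$.
3. Take $\Lambda=N^{1/100}$ and blocks from family 2. Then $\kappa=O(\log N)$, and the seed fails with probability at most $\exp(-N^{1/200})$.

The recursion has depth three, so the subgaussian constant of family 3 is absolute. ∎

## 5. The sketch, and the proof of Theorem 2

Let $L=\lceil n/m\rceil$. Draw one seed for the scheme of Theorem 3 in dimension $m$, and then conditionally independent matrices $R_1,\dots,R_L$. Pad $v\in\mathbb R^n$ with zeros, cut it into pieces $v_{(1)},\dots,v_{(L)}\in\mathbb R^m$, and set
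$$Sv=\sum_{i=1}^LR_iv_{(i)}.$$
Drawing and applying $S$ cost $O(Lm\log m)=O(n\log m)$.

Define $\mathcal D_{m,n}$ as the law of $S$ conditioned on the seed being good. The unconditioned procedure samples it up to total variation error $\exp(-m^{1/200})$. It suffices to prove Theorem 2 for each fixed good seed.

**A fixed pair.** Let $Z(v,v')=\langle Sv,Sv'\rangle-\langle v,v'\rangle$, and take $v,v'\in\mathbb B$. Since each $R_i$ is orthogonal,
$$Z(v,v')=\sum_{i\ne j}\langle R_iv_{(i)},R_jv'_{(j)}\rangle=4\,\mathbb E_I\langle X_I,Y_I\rangle.$$
Here $I$ is a uniform random subset of $[L]$, $X_I=\sum_{i\in I}R_iv_{(i)}$ and $Y_I=\sum_{j\notin I}R_jv'_{(j)}$.

For fixed $I$, the vectors $X_I$ and $Y_I$ are independent. Their inner products with any unit vector have variance proxy $\sigma^2=K^2/m$. Let $g$ be an independent standard Gaussian vector in $\mathbb R^m$. For $|\lambda|\le m/(6K^2)$,
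$$\mathbb Ee^{4\lambda\langle X_I,Y_I\rangle}\le\mathbb Ee^{8\lambda^2\sigma^2\|Y_I\|^2}=\mathbb Ee^{4\lambda\sigma\langle g,Y_I\rangle}\le\mathbb Ee^{8\lambda^2\sigma^4\|g\|^2}=(1-16\lambda^2\sigma^4)^{-m/2}.$$
Since $16\lambda^2\sigma^4\le1/2$, Jensen's inequality in $I$ gives
$$\mathbb Ee^{\lambda Z(v,v')}\le\exp(16K^4\lambda^2/m)\qquad\text{for }|\lambda|\le m/(6K^2).\tag{10}$$
By Markov's inequality and homogeneity, all $v,v'\in\mathbb R^n$ and $p>0$ satisfy
$$\mathbb P\Big(|Z(v,v')|>C\big(\sqrt{p/m}+p/m\big)\|v\|\|v'\|\Big)\le2e^{-p}.\tag{11}$$

**Chaining.** By continuity and monotone convergence, we may assume that $T$ is finite. Put $\Delta=(w(T)+u)/\sqrt m\le1$. Take the sets $T_j$ from (F4), and let $v_j\in T_j$ be a nearest point to $v\in T$. Then $v_j=v$ for large $j$, and
$$\sum_{j\ge1}\sqrt{2^j/m}\;\|v_j-v_{j-1}\|\le C\Delta.\tag{12}$$
Let $j_0$ be the least integer with $2^{j_0}\ge u^2$, and let $j_1=\log_2m\ge j_0$. Put $E_{j_0}=T_{j_0}$, and for $j>j_0$ put $E_j=T_j\cup T_{j-1}\cup(T_j-T_{j-1})$. Then $|E_j|^2\le e^{5\cdot2^j}$.

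Apply (11) with $p=8\cdot2^j$ to all pairs in $E_j$. Except with probability $\sum_{j\ge j_0}2e^{-3\cdot2^j}\le e^{-u^2}$,
$$|Z(a,b)|\le C\big(\sqrt{2^j/m}+2^j/m\big)\|a\|\|b\|\qquad\text{for all }j\ge j_0,\ a,b\in E_j.\tag{13}$$
Assume (13) and let $v,v'\in T$. Telescoping gives
$$Z(v_{j_1},v'_{j_1})=Z(v_{j_0},v'_{j_0})+\sum_{j_0<j\le j_1}\big[Z(v_j-v_{j-1},v'_j)+Z(v_{j-1},v'_j-v'_{j-1})\big].$$
In this range $2^j\le m$, and also $2^{j_0}\le2u^2$. So (12) and (13) give $|Z(v_{j_1},v'_{j_1})|\le C\Delta$. Taking $v'=v$ shows that $\|Sv_{j_1}\|\le C$.

For $j>j_1$ and $a\in E_j$, (13) gives $\|Sa\|\le C\sqrt{2^j/m}\,\|a\|$. By (12), the remainder $r=v-v_{j_1}$ satisfies $\|r\|+\|Sr\|\le C\Delta$. The same holds for $r'=v'-v'_{j_1}$. By Cauchy–Schwarz,
$$|Z(v,v')-Z(v_{j_1},v'_{j_1})|\le|Z(r,v'_{j_1})|+|Z(v_{j_1},r')|+|Z(r,r')|\le C(\Delta+\Delta^2).$$
Hence $|Z(v,v')|\le C\Delta$ for all $v,v'\in T$. ∎

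## 6. Proof of Theorem 1, and optimality

Write $e_t=A(x^t-x^{\rm LS})$. Let $T$ be $\mathcal K\cap\mathbb B$, together with $e_0/\|e_0\|$ if $e_0\ne0$. Then $w(T)\le\mathcal W+1$.

Set $C_0=16C_1^2$ and $u=\rho\sqrt m/(4C_1)$. The hypothesis on $m$ gives $u\ge\mathcal W+1$, so $w(T)+u\le2u\le\sqrt m$. By Theorem 2 and homogeneity, with probability at least $1-e^{-\rho^2m/C_0}$,
$$|Z(v,v')|\le\tfrac\rho2\|v\|\|v'\|\qquad\text{for all }v,v'\in\mathcal K\cup\{e_0\}.\tag{14}$$
Assume (14).

Put $r=Ax^{\rm LS}-y$. In terms of $e=A(x-x^{\rm LS})$, the objective in (1) equals, up to a constant,
$$\tfrac12\|S(e-e_t)\|^2+\langle e_t+r,e\rangle.$$
It is minimized over the closed convex set $A(\mathcal C-x^{\rm LS})\subseteq\mathcal K$, which contains $0$. On this set $\|Se\|^2\ge\frac34\|e\|^2$ by (14). The objective is therefore coercive, and a minimizer $e_{t+1}\in\mathcal K$ exists.

The first-order conditions for $e_{t+1}$ and for $x^{\rm LS}$ give
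$$\langle S^\top S(e_{t+1}-e_t)+e_t+r,\;e_{t+1}\rangle\le0,\qquad\langle r,e_{t+1}\rangle\ge0.$$
Together they imply $\|Se_{t+1}\|^2\le Z(e_t,e_{t+1})$. By (14),
$$(1-\rho/2)\|e_{t+1}\|^2\le(\rho/2)\|e_t\|\|e_{t+1}\|,$$
so $\|e_{t+1}\|\le\rho\|e_t\|$. Induction gives the stated rate. Any starting point in $\mathcal C$ has its error vector in $\mathcal K$, so (14) covers it too. ∎

**Optimality of the number of rows.** Take $\mathcal C=\mathbb R^d$, $y=0$, and any $A$ with orthonormal columns. Then $\mathcal W^2\asymp d$. Put $G=A^\top S^\top SA$.

If the step (1) exists from every starting point, then $G$ is invertible and the step is $x\mapsto(I-G^{-1})x$. Contraction by $\rho<1/3$ from every starting point forces $\|I-G^{-1}\|_{\rm op}\le\rho$. All singular values of $SA$ then lie in $[1-\rho,1+\rho]$.

So any distribution of $S$, independent of $A$, that gives the conclusion of Theorem 1 with probability $0.99$ is an oblivious subspace embedding with distortion $\rho$. Nelson and Nguyen [NN] proved that such an embedding needs $m=\Omega(\min\{n,d/\rho^2\})$ rows.

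**Matrix-valued problems.** Theorems 1 and 2 also hold when $S$ acts on the columns of $n\times q$ matrices with the Frobenius inner product, as in the nuclear-norm example of [PW]. If $\|v\|_F,\|v'\|_F\le1$, then $Z(v,v')=\operatorname{tr}\big((S^\top S-I)v'v^\top\big)$, and $v'v^\top$ has nuclear norm at most $1$. It is therefore a convex combination of matrices $ab^\top$ with $a,b\in\mathbb B$. By Jensen's inequality, (10) still holds, and the rest of both proofs is unchanged.
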